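\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\m}{\mathbf}
\newcommand{\eq}{\approx}
\newcommand{\tr}{\triangleright}
\newcommand{\To}{\Rightarrow}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\Qe}{\mathrm{Qe}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathbb{F}}

\title{The finite basis problem for three-element algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{08B05, 03C05, 03D35, 08A55}

\begin{document}

\begin{abstract}
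It is proved that no algorithm decides whether a three-element algebra of finite signature is finitely based. Since every two-element algebra is finitely based, three is the least size at which Tarski's finite basis problem is undecidable. The algebras used in the proof are flat extensions of two-element partial algebras. They also show that, for three-element algebras, (i) it is undecidable whether the finite members of the generated variety form a first-order definable class; and (ii) there is no computable bound on the number of variables needed in a finite basis.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

An algebra of finite signature is \emph{finitely based} if all the equations that it satisfies are consequences of finitely many of them. Lyndon~\cite{Lyn51} proved that every two-element algebra is finitely based, and Murski\u{\i}~\cite{Mur65} found a three-element groupoid that is not. \emph{Tarski's finite basis problem}~\cite{Tar68} asks for an algorithm that decides, given the operation tables of a finite algebra, whether it is finitely based. McKenzie~\cite{McK96b} showed that there is no such algorithm, and Willard~\cite{Wil97} gave a second proof.

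Both proofs use algebras with elements indexed by the states of a Turing machine, and hence of unbounded size. They leave open whether the problem is decidable for algebras of a fixed size, and in particular whether Lyndon's theorem can be followed by an effective classification in the three-element case. If the signature is also fixed, then there are only finitely many algebras to consider; for recent work of this kind on small semigroups and idempotent semirings, see~\cite{AHJLN26,Wan26}. We know of no earlier result, positive or negative, for the class of all algebras of a fixed size greater than two. In this paper, we settle the question for every such size.

Let us first fix some notation. All signatures are finite. For an algebra $\m{A}$, we write $\V(\m{A})$ for the variety generated by $\m{A}$, $\Eq(\m{A})$ for the set of equations satisfied by $\m{A}$, and $\Eq_n(\m{A})$ for the set of those with at most $n$ variables. A \emph{basis} for $\m{A}$ is a subset of $\Eq(\m{A})$ whose models are exactly the members of $\V(\m{A})$. By a theorem of Birkhoff~\cite{Bir35}, if $\m{A}$ is finite, then $\Eq_n(\m{A})$ follows from a finite subset of itself. So a finite algebra $\m{A}$ is finitely based if and only if $\Eq_n(\m{A})$ is a basis for some $n$.

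Our starting point is the method by which Metcalfe and Santschi~\cite{MS24} showed that no non-trivial class of idempotent semifields is finitely based: passing from a structure to its \emph{flat extension} turns its quasiequations into equations. In Section~\ref{s:flat}, we set out this translation for partial algebras, in which generality it is due to Jackson~\cite{Jac08}. A flat extension has just one additional element, so it suffices to make the quasiequations of a \emph{two-element} partial algebra encode a computation. (The non-finitely based three-element semiring of~\cite{JRZ22} is also a flat extension of this kind.)

In Section~\ref{s:guards}, we show how to impose an arbitrary finite set of Horn clauses on such a partial algebra without adding elements. Each clause is given an operation that acts as a projection where the clause holds and provides the operations of a Boolean ring where it fails. The idea of making unwanted configurations harmless by letting them activate further operations is taken from McKenzie~\cite{McK96a}. In Section~\ref{s:blocks}, we replace the elements of a larger structure by blocks of bits in such a way that overlapping or permuted blocks cause no interference. The machine can then be stored in the arities and tables of the operations, and in Section~\ref{s:basis}, we prove:

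\begin{thmA}
For each $n\ge 3$, there is no algorithm that decides whether an $n$-element algebra is finitely based.
\end{thmA}

By Lyndon's theorem, the bound $n\ge 3$ is optimal. In Section~\ref{s:related}, we apply the construction to two related problems. Ham and Jackson~\cite{HJ22} used McKenzie's algebras to show that first-order definability of the class of finite members of $\V(\m{A})$ is an undecidable property of a finite algebra $\m{A}$. Again, three elements are enough:

\begin{thmB}
There is no algorithm that decides, for a three-element algebra $\m{A}$, whether the finite members of $\V(\m{A})$ are the finite models of a first-order sentence. The same is true with `finite set of equations' in place of `first-order sentence'.
\end{thmB}

Finally, we show that when a finite basis exists, its size cannot be predicted:

\begin{thmC}
There is no computable function that assigns to each three-element algebra $\m{A}$ a number $n$ such that $\Eq_n(\m{A})$ is a basis whenever $\m{A}$ is finitely based.
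\end{thmC}

\section{Flat extensions of partial algebras}\label{s:flat}

The results of this section are versions of results in~\cite{Jac08}; we include short proofs that keep track of the number of variables.

Consider a signature without constant symbols that contains binary symbols $\vee$ and $\tr$. A \emph{partial algebra} $\m{B}$ consists of a non-empty set $B$ and, for each symbol, a partial function on $B$ of the appropriate arity. We always require that, for all $a,b\in B$,
\[
a\vee b\text{ is defined if and only if }a=b,\qquad a\vee a=a,\qquad a\tr b=b.
\]
A \emph{homomorphism} of partial algebras is a map $\chi$ such that $f(\bar a)=b$ implies $f(\chi\bar a)=\chi(b)$ for each symbol $f$. An equation \emph{holds} under an assignment if both sides are defined and have the same value; in particular, $t\eq t$ expresses that $t$ is defined. A \emph{quasiequation} $\Gamma\To s\eq t$, where $\Gamma$ is a finite set of equations, is satisfied by $\m{B}$ if $s\eq t$ holds under every assignment under which all members of $\Gamma$ hold. We write $\Qe(\m{B})$ for the set of quasiequations satisfied by $\m{B}$, and $\Qe_n(\m{B})$ for the set of those with at most $n$ variables.

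The \emph{flat extension} $\flat(\m{B})$ is the (total) algebra on $B\cup\{\top\}$, where $\top\notin B$, in which an operation takes its value in $\m{B}$ if this is defined, and the value $\top$ otherwise. So $\vee$ becomes a semilattice operation, and a term has a value different from $\top$ exactly when its variables have values in $B$ and it is defined in $\m{B}$.

For the rest of this section, let $\m{P}$ be a finite partial algebra with an element $0$ such that $f(0,\dots,0)=0$ for every symbol $f$, and let $r$ be the largest arity of a symbol.

\begin{lemma}[cf.~\cite{Jac08}, {\cite[Section~2]{MS24}}]\label{l:translate}
For any partial algebra $\m{B}$ and $n\ge 1$,
\[
\flat(\m{B})\models\Eq_n(\flat(\m{P}))\iff\m{B}\models\Qe_n(\m{P}).
\]
Moreover, in each member of $\Eq(\flat(\m{P}))$, the same variables occur on both sides.
\end{lemma}

\begin{proof}
Let $\theta=(\{s_1\eq t_1,\dots,s_j\eq t_j\}\To s\eq t)$ be a quasiequation, and let $w$ be a $\tr$-product of all the variables of $\theta$ and all the terms $s_i\vee t_i$. In a flat extension, $w\neq\top$ if and only if no variable of $\theta$ has the value $\top$ and the premises of $\theta$ hold. Hence a partial algebra satisfies $\theta$ if and only if its flat extension satisfies $(s\vee t)\tr w\eq w$. Applying this to both $\m{P}$ and $\m{B}$ gives the left-to-right direction.

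Now let $s\eq t\in\Eq(\flat(\m{P}))$. If a variable occurred on only one side, then assigning $\top$ to it and $0$ to all other variables would refute the equation. So $s$ and $t$ contain the same variables. It follows that a flat extension satisfies $s\eq t$ if and only if the underlying partial algebra satisfies $\{s\eq s\}\To s\eq t$ and $\{t\eq t\}\To s\eq t$. This gives the right-to-left direction.
\end{proof}

\begin{lemma}\label{l:subdirect}
If $n\ge 2r+1$, then every non-trivial model of $\Eq_n(\flat(\m{P}))$ is a subdirect product of flat extensions of partial algebras.
\end{lemma}

\begin{proof}
Let $\m{A}$ be such a model, and note that $\vee$ is a semilattice operation of $\m{A}$. Consider distinct $a,b\in A$; by symmetry, we may assume that $a\vee b\neq a$. Define
\[
F:=\{u\in A\mid u\tr a=a\}.
\]
Suppose that $s,t_1,\dots,t_j$ are terms in at most $n-1$ variables such that, in $\flat(\m{P})$, $s\neq\top$ whenever $t_1,\dots,t_j\neq\top$. Then $\flat(\m{P})$ satisfies $s\tr w\eq w$, where $w:=t_1\tr(\cdots(t_j\tr z))$ and $z$ is a new variable. Assigning $a$ to $z$, we see that in $\m{A}$, the value of $s$ is in $F$ whenever the values of $t_1,\dots,t_j$ are in $F$. In particular, for every symbol $f$:
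\begin{enumerate}[label=(\roman*)]
\item if $f(\bar u)\in F$, then each $u_i\in F$;
\item if $u\vee v\in F$ and $v\vee w\in F$, then $u\vee w\in F$;
\item if $f(\bar u)\in F$ and each $u_i\vee v_i\in F$, then $f(\bar u)\vee f(\bar v)\in F$;
\item if $u,v\in F$, then $(u\tr v)\vee v\in F$.
\end{enumerate}
Let $u\equiv v$ if either $u\vee v\in F$ or $u,v\notin F$. By (i) and (ii), $\equiv$ is an equivalence relation and $F$ is a union of $\equiv$-classes. By (i) and (iii), $\equiv$ is a congruence.

The equations $x\tr x\eq x$ and $(x\vee y)\tr x\eq x\vee y$ of $\flat(\m{P})$ yield $a\in F$ and $a\vee b\notin F$. So $a\not\equiv b$, and $A\setminus F$ is a $\equiv$-class, which is absorbing by (i). The remaining classes form a partial algebra $\m{B}$: the requirement on $\vee$ follows from the definition of $\equiv$, and the requirement on $\tr$ from (iv). Hence $\m{A}/{\equiv}$ is isomorphic to $\flat(\m{B})$, and quotients of this form separate the elements of $\m{A}$.
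\end{proof}

\begin{proposition}\label{p:flat}
Let $n\ge 2r+1$, and suppose that every partial algebra satisfying $\Qe_n(\m{P})$ satisfies $\Qe(\m{P})$. Then $\flat(\m{P})$ is finitely based.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:subdirect}, a non-trivial model of $\Eq_n(\flat(\m{P}))$ is a subdirect product of algebras $\flat(\m{B})$, each of which also satisfies $\Eq_n(\flat(\m{P}))$. By Lemma~\ref{l:translate}, each such $\m{B}$ satisfies $\Qe_n(\m{P})$, and hence $\Qe(\m{P})$. By Lemma~\ref{l:translate} again, $\flat(\m{B})$ satisfies $\Eq(\flat(\m{P}))$. So $\Eq_n(\flat(\m{P}))$ is a basis.
\end{proof}

\section{Guarded operations}\label{s:guards}

Throughout this section, $\m{K}$ is a relational structure on $\{0,1\}$ each of whose relations contains the tuple $(0,\dots,0)$. An \emph{atom} is a formula $R(\bar x)$ or $x\eq y$, and a \emph{Horn clause} is an expression $\pi\To\kappa$, where $\pi$ is a finite set of atoms and $\kappa$ is an atom.

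Let $\m{D}$ be a structure of the same signature as $\m{K}$, and let $\alpha(\bar a)$ be an atom with arguments in $D$ that is false in $\m{D}$. A map $\chi$ into $\{0,1\}$ \emph{refutes} $\alpha(\bar a)$ if $\alpha(\chi\bar a)$ is false in $\m{K}$. We call $\m{D}$ \emph{representable} if each of its false atoms is refuted by a homomorphism $\m{D}\to\m{K}$; that is, if $\m{D}$ embeds into a direct power of $\m{K}$.

\begin{remark}\label{r:diagram}
Clearly, substructures of representable structures are representable. Also, if a finite structure $\m{D}$ satisfies all Horn clauses with at most $|D|$ variables that are satisfied by $\m{K}$, then $\m{D}$ is representable. Indeed, regard the elements of $D$ as variables, let $\pi$ be the set of atoms that are true in $\m{D}$, and let $\alpha$ be false in $\m{D}$. Then $\pi\To\alpha$ fails in $\m{D}$, hence in $\m{K}$, and an assignment witnessing this is a homomorphism that refutes $\alpha$.
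\end{remark}

Now let $\Phi$ be a finite set of Horn clauses. We do \emph{not} assume that $\m{K}$ satisfies $\Phi$. Let $\m{P}=\m{P}(\m{K},\Phi)$ be the partial algebra on $\{0,1\}$ that has, besides $\vee$ and $\tr$, the following operations.
\begin{itemize}
\item For each relation symbol $R$, an operation $p_R(\bar x)$ that is defined exactly when $R(\bar x)$ holds, and then has the value $x_1$.
\item For each $\varphi=(\pi\To\kappa)\in\Phi$, with variables $\bar x$, a \emph{guarded operation} $g_\varphi(\bar x,u,v,w)$ that is defined exactly when $\pi$ holds at $\bar x$, and then has the value
\[
g_\varphi(\bar x,u,v,w):=
\begin{cases}
u & \text{if $\kappa$ holds at $\bar x$,}\\
uv+w\pmod 2 & \text{otherwise.}
\end{cases}
\]
\end{itemize}
Every atom holds when all its arguments are $0$, so $f(0,\dots,0)=0$ for each operation $f$, and the results of Section~\ref{s:flat} apply to $\m{P}$. As before, $r$ denotes the largest arity of an operation.

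If $\m{D}$ is a model of $\Phi$, then the same definitions produce a partial algebra $\m{D}^+$ on $D$, since the second case never occurs. All operations of $\m{D}^+$ are restrictions of projections. Conversely, we regard any partial algebra of this signature also as a relational structure, by reading $R(\bar x)$ as $p_R(\bar x)\eq x_1$. In this way, atoms become equations and Horn clauses become quasiequations, and we recover $\m{K}$ from $\m{P}$ and $\m{D}$ from $\m{D}^+$.

The domain of each operation $f$ of $\m{P}$ is defined by a set of atoms $\delta_f$, namely $\{x\eq y\}$, $\emptyset$, $\{R(\bar x)\}$, or $\pi$. Call a partial algebra $\m{B}$ \emph{standard} if $\delta_f$ defines the domain of $f$ in $\m{B}$ for each $f$. Every $\m{D}^+$ is standard, and so is every model of $\Qe_r(\m{P})$. A \emph{partial homomorphism} on $E\subseteq B$ is a map $\chi\colon E\to\{0,1\}$ such that $f(\chi\bar a)=\chi(b)$ in $\m{P}$ whenever $f(\bar a)=b$ in $\m{B}$ with $\bar a$ and $b$ in $E$.

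\begin{lemma}\label{l:witness}
Suppose that a quasiequation $\theta$ fails in a standard partial algebra $\m{B}$ under some assignment, and let $E$ be the set of values of those subterms of $\theta$ that are defined. Then there is a false atom $\alpha(\bar a)$ with $\bar a$ in $E$ such that, if some partial homomorphism on $E$ refutes $\alpha(\bar a)$, then $\theta$ fails in $\m{P}$.
\end{lemma}

\begin{proof}
Let $s\eq t$ be the conclusion of $\theta$. If $s$ and $t$ are defined, let $\alpha(\bar a)$ be the equality of their values. Otherwise, take a minimal undefined subterm $f(t_1,\dots,t_j)$ of $s$ or $t$, and let $\alpha(\bar a)$ be a member of $\delta_f$ that is false at the values of $t_1,\dots,t_j$.

Compose the assignment with a partial homomorphism $\chi$ on $E$ that refutes $\alpha(\bar a)$. By induction, each subterm of $\theta$ that had a value $b$ now has the value $\chi(b)$. So the premises of $\theta$ hold in $\m{P}$, but either $s$ and $t$ have different values or one of them is undefined.
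\end{proof}

\begin{lemma}\label{l:plus}
Let $\m{D}$ be a finite model of $\Phi$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every homomorphism $\m{D}\to\m{K}$ is a homomorphism $\m{D}^+\to\m{P}$.
\item If all substructures of $\m{D}$ with at most $n$ elements are representable, then $\flat(\m{D}^+)\models\Eq_n(\flat(\m{P}))$.
\item $\flat(\m{D}^+)\in\V(\flat(\m{P}))$ if and only if $\m{D}$ is representable.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), only the guarded operations need comment. If $g_\varphi(\bar c,u,v,w)$ is defined in $\m{D}^+$, then it equals $u$, and both $\pi$ and $\kappa$ hold at $\bar c$. So they hold at the image of $\bar c$, where $g_\varphi$ is therefore defined and acts as the same projection.

For (b), suppose that a quasiequation with at most $n$ variables fails in $\m{D}^+$. The set $E$ of Lemma~\ref{l:witness} consists of the values of these variables, so it carries a representable model of $\Phi$. By (a), applied to this model, the quasiequation fails in $\m{P}$. Hence $\m{D}^+\models\Qe_n(\m{P})$, and Lemma~\ref{l:translate} applies.

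The right-to-left direction of (c) follows from (b). Conversely, if $\flat(\m{D}^+)\in\V(\flat(\m{P}))$, then $\m{D}^+\models\Qe(\m{P})$, by Lemma~\ref{l:translate}, and $\m{D}$ is representable, by Remark~\ref{r:diagram}.
\end{proof}

We now show that, as far as finite bases are concerned, only the models of $\Phi$ matter.

\begin{proposition}\label{p:guards}
Let $n\ge 1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If every finite non-representable model of $\Phi$ has a non-representable substructure with at most $n$ elements, then $\flat(\m{P})$ is finitely based.
\item If some finite non-representable model of $\Phi$ has no such substructure, then $\Eq_n(\flat(\m{P}))$ is not a basis for $\flat(\m{P})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (b) is immediate from Lemma~\ref{l:plus}(b) and (c).

For (a), let $N:=\max(n,2r+1)$, let $\m{B}$ be a partial algebra satisfying $\Qe_N(\m{P})$, and let $\theta$ be a quasiequation that fails in $\m{B}$. By Proposition~\ref{p:flat}, it suffices to show that $\theta$ fails in $\m{P}$. Take the finite set $E$ and the false atom $\alpha(\bar a)$ provided by Lemma~\ref{l:witness}.

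For an endomorphism $m$ of $\m{B}$, let $\Delta(m)$ be the set of atoms $\beta(\bar b)$ with $\bar b$ in $E$ such that $\beta(m\bar b)$ is true. There are only finitely many atoms with arguments in $E$, and $\alpha(\bar a)\notin\Delta(\mathrm{id})$. So we may choose $m$ such that $\Delta(m)$ is maximal subject to $\alpha(\bar a)\notin\Delta(m)$. Let $\m{D}$ be the relational structure induced on $m[E]$. It suffices to find a partial homomorphism $\chi$ on $D$ that refutes $\alpha(m\bar a)$, since $\chi m$ is then a partial homomorphism on $E$ that refutes $\alpha(\bar a)$.

\smallskip
\emph{Case 1: $\m{D}$ is a model of $\Phi$.}
Since $N\ge n$, all substructures of $\m{D}$ with at most $n$ elements are representable, by Remark~\ref{r:diagram}. By assumption, $\m{D}$ is therefore representable, and some homomorphism $\chi\colon\m{D}\to\m{K}$ refutes $\alpha(m\bar a)$. Now $\m{B}$ is standard and satisfies $\pi\cup\{\kappa\}\To g_\varphi(\bar x,u,v,w)\eq u$ for each $\varphi=(\pi\To\kappa)\in\Phi$. So its operations agree on $D$ with those of $\m{D}^+$, and $\chi$ is a partial homomorphism, by Lemma~\ref{l:plus}(a).

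\smallskip
\emph{Case 2: some $\varphi=(\pi\To\kappa)\in\Phi$ fails at a tuple $\bar c$ in $D$.}
Since $\pi$ holds at $\bar c$, we obtain total operations on $B$ by setting
\[
h(u):=g_\varphi(\bar c,u,u,u),\qquad u\oplus v:=g_\varphi(\bar c,u,u,v),\qquad u\odot v:=g_\varphi(\bar c,u,v,h(u)).
\]
Let $u\sim v$ mean that $u\oplus v=h(u)$. If the same definitions are made in $\m{P}$, for a tuple $\bar c$ satisfying $\pi$, then there are just two possibilities:
\begin{itemize}
\item $\kappa$ holds at $\bar c$, the map $h$ is the identity, and $\sim$ relates all elements;
\item $\kappa$ fails at $\bar c$, the map $h$ is constantly $0$, the operations $\oplus$ and $\odot$ are those of the field $\F_2$, and $\sim$ is equality.
\end{itemize}
Every Boolean function that vanishes at $(0,\dots,0)$ is given by a polynomial over $\F_2$ without constant term, and hence by a term in $\oplus$ and $\odot$. For each atom $\beta$ of the form $R(x_1,\dots,x_j)$ or $x_1\eq x_2$, choose such a term $\hat\beta$ that vanishes in $\F_2$ exactly where $\beta$ holds in $\m{K}$. For each operation $f$ of $\m{P}$, choose such a term $\hat f$ that agrees in $\F_2$ with $f$ on its domain. The following statements are then true in $\m{P}$ under both possibilities:
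\begin{enumerate}[label=(\roman*)]
\item $h$ is an endomorphism, and $\kappa$ holds at $h\bar c$;
\item $\sim$ is an equivalence relation compatible with $\oplus$ and $\odot$, and the quotient is a Boolean ring (not necessarily with a unit) whose zero class contains every $h(u)$;
\item if $\beta(\bar u)$, then $\hat\beta(\bar u)\sim h(u_1)$;
\item if $\beta(h\bar u)$ and $\hat\beta(\bar u)\sim h(u_1)$, then $\beta(\bar u)$;
\item if $f(\bar u)=v$, then $\hat f(\bar u)\sim v$.
\end{enumerate}
After replacing $\bar c$ by variables and adding $\pi$ to the premises, each statement is expressed by quasiequations with at most $2r+1$ variables. So (i)--(v) are true also in $\m{B}$.

By (i), $hm$ is an endomorphism and $\Delta(hm)$ properly contains $\Delta(m)$. By the choice of $m$, the atom $\alpha(hm\bar a)$ is true. Since $\alpha(m\bar a)$ is false, (iv) shows that $\hat\alpha(m\bar a)$ represents a non-zero element of the Boolean ring $B/{\sim}$. Every non-zero element of a Boolean ring is sent to $1$ by some ring homomorphism onto $\F_2$. Composing with the quotient map, we obtain $\chi\colon B\to\{0,1\}$ with $\hat\alpha(\chi m\bar a)=1$, that is, $\chi$ refutes $\alpha(m\bar a)$.

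Finally, $\chi$ preserves atoms, by (iii). So if $f(\bar u)=v$ in $\m{B}$, then $\delta_f$ holds at $\chi\bar u$, and $f(\chi\bar u)=\hat f(\chi\bar u)=\chi(v)$ in $\m{P}$, by (v). Hence $\chi$ restricts to the required partial homomorphism.
\end{proof}

\section{Reduction to two elements}\label{s:blocks}

Let $\m{T}$ be a relational structure on $\{0,1,\dots,t\}$, where $t\ge 1$, each of whose relations contains $(0,\dots,0)$. Call a (possibly empty) structure $\m{D}$ of the same signature \emph{separated} if for every relation symbol $R$ and tuple $\bar a\notin R^{\m{D}}$, there is a homomorphism $\eta\colon\m{D}\to\m{T}$ with $\eta\bar a\notin R^{\m{T}}$. We construct a two-element structure $\m{K}$ for which representability expresses this property.

Let $k:=t+4$, and identify the members of $\{0,1\}^k$ with the subsets of $\{1,\dots,k\}$. Let $C\subseteq\{0,1\}^k$ consist of
\[
\emptyset,\qquad\{1\},\qquad\{i,i+1\}\ \ (1\le i<k),\qquad\text{and all $X$ with }3\le|X|\le k-1.
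\]
The \emph{value} of $X\in C$ is $\val(X):=|X|-2$ if $3\le|X|\le k-2$, and $\val(X):=0$ otherwise. Note that $\val$ maps $C$ onto $T$. The structure $\m{K}$ has the $k$-ary relation $C$ and, for each $d$-ary relation symbol $R$ of $\m{T}$, the $dk$-ary relation
\[
R^{\m{K}}:=\{(X_1,\dots,X_d)\in C^d\mid(\val(X_1),\dots,\val(X_d))\in R^{\m{T}}\}.
\]
Each of these relations contains $(0,\dots,0)$. The \emph{block axioms} are the following Horn clauses, where barred variables are $k$-tuples and $z,z'$ are further variables:
\begin{align*}
R(\bar x_1,\dots,\bar x_d)&\To C(\bar x_i) &&(1\le i\le d),\\
C(\bar x),\ C(\bar y),\ x_i\eq y_i&\To x_j\eq y_j &&(1\le i,j\le k),\\
C(\bar x),\ C(\bar y),\ x_i\eq y_j&\To z\eq z' &&(1\le i,j\le k,\ i\neq j).
\end{align*}

Let $\m{F}$ be a model of the block axioms with more than one element, and call the members of $C^{\m{F}}$ \emph{blocks}. Then each block has $k$ distinct entries, distinct blocks have no entry in common, and the other relations hold only between blocks. So the blocks form a structure $\m{F}^\circ$ of the signature of $\m{T}$. Conversely, any non-empty structure $\m{D}$ of this signature is isomorphic to $(\m{D}^{(k)})^\circ$, where $\m{D}^{(k)}$ is the model of the block axioms on $D\times\{1,\dots,k\}$ with blocks $((a,1),\dots,(a,k))$, for $a\in D$, related as in $\m{D}$.

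\begin{lemma}\label{l:blocks}
Let $\m{F}$ be a model of the block axioms with more than one element. Then $\m{F}$ is representable if and only if $\m{F}^\circ$ is separated.
\end{lemma}

\begin{proof}
A map $\chi\colon F\to\{0,1\}$ is a homomorphism $\m{F}\to\m{K}$ if and only if it sends every block into $C$ and $\bar b\mapsto\val(\chi\bar b)$ is a homomorphism $\m{F}^\circ\to\m{T}$. The left-to-right direction follows at once.

For the converse, suppose that $\m{F}^\circ$ is separated. Call $\chi$ \emph{neutral} if it sends every block to a member of $C$ of value $0$, and note that neutral maps are homomorphisms. In particular, we obtain a homomorphism by sending exactly one entry of each block to $0$, the other entries to $1$, and the elements outside the blocks anywhere. Such maps separate the elements of $F$, so every false equality is refuted.

Consider next a $k$-tuple $\bar u$ that is not a block. If every block has an entry that does not occur in $\bar u$, then a map of the kind just described sends $\bar u$ to $(1,\dots,1)\notin C$. Otherwise, there are a block $\bar b$ and a permutation $\sigma\neq\mathrm{id}$ such that $u_{\sigma(i)}=b_i$ for all $i$. If $X$ is $\{1\}$ or $\{i,i+1\}$, then the map that sends $\bar b$ to $X$ and all other elements to $0$ is neutral, and sends $\bar u$ to $\sigma[X]$. If all these sets $\sigma[X]$ were in $C$, then $\sigma$ would fix $1$ and send consecutive numbers to consecutive numbers, yielding $\sigma=\mathrm{id}$. So $C(\bar u)$ is refuted in either case.

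Finally, consider a false atom $R(\bar u_1,\dots,\bar u_d)$. If some $\bar u_i$ is not a block, then any homomorphism that refutes $C(\bar u_i)$ refutes this atom too. Otherwise, take a homomorphism $\eta\colon\m{F}^\circ\to\m{T}$ with $(\eta(\bar u_1),\dots,\eta(\bar u_d))\notin R^{\m{T}}$. Send each block $\bar b$ to a member of $C$ of value $\eta(\bar b)$, and all other elements to $0$. This is a homomorphism that refutes the atom.
\end{proof}

\begin{remark}\label{r:translation}
Let $\psi$ be a Horn clause without equality in the signature of $\m{T}$, where we allow also the false conclusion $\bot$. Obtain $\psi^{(k)}$ by replacing each variable $x$ with a $k$-tuple $\bar x$, adding the premises $C(\bar x)$, and replacing $\bot$ with $z\eq z'$ for new variables $z,z'$. If $\m{F}$ is as in Lemma~\ref{l:blocks}, then clearly $\m{F}\models\psi^{(k)}$ if and only if $\m{F}^\circ\models\psi$.
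\end{remark}

\section{The finite basis problem}\label{s:basis}

A \emph{two-counter machine} $\M$ has finitely many states, including an initial state $q_0$ and a halting state $q_h$. Each state $q\neq q_h$ carries one instruction concerning one of the two counters: either `increase the counter and go to $q'$', or `if the counter is zero, go to $q'$; otherwise, decrease it and go to $q''$'. The \emph{run} of $\M$ starts in the configuration $(q_0,0,0)$. No algorithm decides whether the run of a given machine halts~\cite[Chapter~14]{Min67}. Let $s(\M)$ be the largest counter value that occurs in the run if it halts, and $\infty$ otherwise.

We use a relational signature with unary symbols $U$ and $W$, binary symbols $S$ and $L$, and a ternary symbol $R_q$ for each state $q$. A \emph{walk of length $j$} in a structure of this signature is a sequence $a_0,\dots,a_j$ such that $S(a_{i-1},a_i)$ for $1\le i\le j$. The following standard simulation of $\M$ by Horn clauses takes the first element $o$ of a walk as its origin. Let $\Psi$ consist of
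\[
\To L(o,o),\qquad L(o,x),\ S(x,x')\To L(o,x'),\qquad\To R_{q_0}(o,o,o),\qquad R_{q_h}(o,x,y)\To\bot,
\]
together with, for each instruction that increases the first counter,
\[
R_q(o,x,y),\ S(x,x')\To R_{q'}(o,x',y),
\]
for each instruction that tests the first counter,
\[
R_q(o,o,y)\To R_{q'}(o,o,y),\qquad R_q(o,x',y),\ S(x,x'),\ L(o,x)\To R_{q''}(o,x,y),
\]
and the corresponding clauses, with the last two arguments of the ternary symbols interchanged, for the second counter.

For $n\ge 1$, call a configuration \emph{$n$-reachable} if it occurs in the run before any counter exceeds $n$. Let $\m{D}_n$ be the structure on $\{0,\dots,n\}$ in which $S$ is the successor relation, $L$ is the usual order $\le$, $U=\{1,\dots,n\}$, $W=\{n\}$, and $R_q$ consists of the triples $(o,o+i,o+j)$ such that $(q,i,j)$ is $n$-reachable.

\begin{lemma}\label{l:machine}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
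\item If $\M$ halts, then every walk in a model of $\Psi$ has length less than $s(\M)$.
\item If $1\le n<s(\M)$, then $\m{D}_n$ is a model of $\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), suppose that a model of $\Psi$ has a walk $a_0,\dots,a_s$, where $s=s(\M)$. Then $L(a_0,a_i)$ for all $i\le s$. By induction along the run, $R_q(a_0,a_i,a_j)$ for each of its configurations $(q,i,j)$. The last of these contradicts the clause with conclusion $\bot$.

For (b), the first three clauses clearly hold, and the fourth holds because no halting configuration is $n$-reachable. In a clause for an instruction, the premises say that a configuration is $n$-reachable and that the relevant case of the instruction applies to it; in particular, $S(x,x')$ and $L(o,x)$ ensure that a counter to be decreased is positive. The conclusion describes the next configuration. Its counter values are at most $n$, so it is also $n$-reachable.
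\end{proof}

Next we define a structure $\m{T}$ that detects walks of arbitrary length. A \emph{flag} is either the symbol $\star$ or a pair $(R,i)$, where $R$ is a $d$-ary relation symbol and $1\le i\le d$. The elements of $\m{T}$ are the sets of flags, numbered so that $\emptyset$ is $0$. A tuple $(Y_1,\dots,Y_d)$ belongs to $R^{\m{T}}$ if and only if
\begin{enumerate}[label=(T\arabic*)]
\item $(R,i)\notin Y_i$ for some $i$;
\item if $R=S$ and $Y_1$ contains $\star$ or $(U,1)$, then $Y_2$ contains $\star$; and
\item if $R=W$, then $Y_1$ does not contain $\star$.
\end{enumerate}
Every relation of $\m{T}$ contains $(\emptyset,\dots,\emptyset)$. Call a walk \emph{bad} if it has positive length, starts outside $U$, and ends in $W$.

\begin{lemma}\label{l:walks}
A structure is separated if and only if it has no bad walk.
\end{lemma}

\begin{proof}
Let $a_0,\dots,a_j$ be a bad walk, and suppose that $\eta$ is a homomorphism to $\m{T}$ with $\eta(a_0)\notin U^{\m{T}}$. Then $(U,1)\in\eta(a_0)$. By (T2), $\star\in\eta(a_i)$ for $1\le i\le j$, contradicting (T3). So the structure is not separated.

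Conversely, suppose that $\m{D}$ has no bad walk, and let $(a_1,\dots,a_d)\notin R^{\m{D}}$. Let $\eta(b)$ consist of the flags $(R,i)$ such that $b=a_i$, together with $\star$ if $R=U$ and there is a walk of positive length from $a_1$ to $b$. The only relation symbol and tuple whose image violates (T1) are $R$ and $(a_1,\dots,a_d)$. Images of pairs in $S^{\m{D}}$ satisfy (T2) by construction, and images of elements of $W^{\m{D}}$ satisfy (T3) because there is no bad walk. So $\eta$ is a homomorphism that sends $(a_1,\dots,a_d)$ outside $R^{\m{T}}$.
\end{proof}

Let $k$ and $\m{K}$ be obtained from $\m{T}$ as in Section~\ref{s:blocks}, and let $\Phi$ consist of the block axioms and the clauses $\psi^{(k)}$ for $\psi\in\Psi$. We define
\[
\m{A}_\M:=\flat(\m{P}(\m{K},\Phi)).
\]
This is an algebra on the set $\{0,1,\top\}$ with finitely many operations, whose tables can be computed from $\M$.

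\begin{proposition}\label{p:main}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\M$ halts, then $\m{A}_\M$ is finitely based.
\item If $1\le n<s(\M)$, then $\Eq_n(\m{A}_\M)$ is not a basis for $\m{A}_\M$.
\end{enumerate}
In particular, $\m{A}_\M$ is finitely based if and only if $\M$ halts.
\end{proposition}

\begin{proof}
For (a), we verify the hypothesis of Proposition~\ref{p:guards}(a) with $n:=k\cdot s(\M)+1$. Let $\m{F}$ be a finite non-representable model of $\Phi$; we may assume that it has more than one element. Then $\m{F}^\circ$ is a model of $\Psi$, by Remark~\ref{r:translation}, and has a bad walk, by Lemmas~\ref{l:blocks} and~\ref{l:walks}. By Lemma~\ref{l:machine}(a), this walk involves at most $s(\M)$ blocks. Their entries form a substructure of $\m{F}$ with fewer than $n$ elements, which is not representable, again by Lemmas~\ref{l:blocks} and~\ref{l:walks}.

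For (b), observe that $\m{D}_n^{(k)}$ is a model of $\Phi$, by Lemma~\ref{l:machine}(b) and Remark~\ref{r:translation}. The structure $\m{D}_n$ has exactly one bad walk, namely $0,1,\dots,n$, so $\m{D}_n^{(k)}$ is not representable. A substructure of $\m{D}_n^{(k)}$ with at most $n$ elements misses one of the $n+1$ blocks entirely, and hence lies in $\m{E}^{(k)}$ for some proper substructure $\m{E}$ of $\m{D}_n$. Since $\m{E}$ has no bad walk, this substructure is representable. Now apply Proposition~\ref{p:guards}(b).
\end{proof}

\begin{mthm}\label{t:basis}
For each $n\ge 3$, there is no algorithm that decides whether an $n$-element algebra is finitely based.
\end{mthm}

\begin{proof}
For $n=3$, Proposition~\ref{p:main} reduces the halting problem to this problem. Next, suppose that a new element, absorbing for all operations, is adjoined to an algebra without constants. The resulting algebra satisfies exactly those equations of the original algebra that have the same variables on both sides. By Lemma~\ref{l:translate}, every equation of $\m{A}_\M$ is of this form. So performing the construction $n-3$ times produces an $n$-element algebra with the same equations as $\m{A}_\M$.
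\end{proof}

\begin{remark}
The arities of the operations of $\m{A}_\M$ grow with $\M$. This is unavoidable, since a three-element set carries only finitely many operations of bounded arity.
\end{remark}

\section{Related problems}\label{s:related}

If $\M$ does not halt, then $\m{A}_\M$ fails to be finitely based in a strong sense. To show this, we use the theorem of Ajtai~\cite{Ajt83} and Furst, Saxe, and Sipser~\cite{FSS84} that the parity of $n$ bits is not computed by any family of Boolean circuits of constant depth, unbounded fan-in, and size polynomial in $n$.

\begin{proposition}\label{p:fo}
If $\M$ does not halt, then the finite members of $\V(\m{A}_\M)$ are not the finite models of any first-order sentence.
\end{proposition}

\begin{proof}
For $n\ge 1$ and $w\in\{0,1\}^n$, define a structure $\m{D}_w$ on $\{0,\dots,n\}\times\{0,1\}$ as follows. The relations $L$ and $R_q$ are the inverse images of those of $\m{D}_n$ under the first projection. The relation $S$ consists of the pairs $((i-1,e),(i,e+w_i))$ for $1\le i\le n$ and $e\in\{0,1\}$, with addition modulo $2$. The set $U$ contains every element except $(0,0)$, and $W=\{(n,1)\}$.

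The first projection preserves $S$, $L$, and each $R_q$, and reflects the relations that occur in conclusions of clauses in $\Psi$. So $\m{D}_w$ is a model of $\Psi$, by Lemma~\ref{l:machine}(b). Moreover, $\m{D}_w$ has a bad walk if and only if $w_1+\dots+w_n$ is odd. Let $\m{A}_w:=\flat((\m{D}_w^{(k)})^+)$. By Lemmas~\ref{l:plus}(c), \ref{l:blocks}, and~\ref{l:walks},
\[
\m{A}_w\in\V(\m{A}_\M)\iff w_1+\dots+w_n\text{ is even.}
\]
The universe of $\m{A}_w$ depends only on $n$, and has $2k(n+1)+1$ elements. Each atom of $\m{D}_w^{(k)}$ depends on at most one bit of $w$, so each entry in an operation table of $\m{A}_w$ depends on a number of bits that is bounded independently of $n$. Given a first-order sentence, we may rewrite it so that its atomic subformulas have the form $f(\bar x)\eq y$ or $x\eq y$, and replace its quantifiers by conjunctions and disjunctions over this universe. Its truth in $\m{A}_w$ is therefore computed from $w$ by circuits of constant depth and polynomial size. Hence it cannot define the finite members of $\V(\m{A}_\M)$.
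\end{proof}

\begin{mthm}\label{t:fo}
There is no algorithm that decides, for a three-element algebra $\m{A}$, whether the finite members of $\V(\m{A})$ are the finite models of a first-order sentence. The same is true with `finite set of equations' in place of `first-order sentence'.
\end{mthm}

\begin{proof}
If $\M$ halts, then $\m{A}_\M$ has both properties, by Proposition~\ref{p:main}(a). Otherwise, it has neither, by Proposition~\ref{p:fo}.
\end{proof}

We conclude by applying Proposition~\ref{p:main}(b) to the machines that do halt.

\begin{mthm}\label{t:bound}
There is no computable function that assigns to each three-element algebra $\m{A}$ a number $n$ such that $\Eq_n(\m{A})$ is a basis whenever $\m{A}$ is finitely based.
\end{mthm}

\begin{proof}
Suppose that there is such a function; we may assume that its values are positive. Given $\M$, compute its value $n$ at $\m{A}_\M$. If $\M$ halts, then $\Eq_n(\m{A}_\M)$ is a basis, by Proposition~\ref{p:main}(a), and so $s(\M)\le n$, by Proposition~\ref{p:main}(b). We could therefore decide whether $\M$ halts by following its run until it halts, repeats a configuration, or has a counter value greater than $n$.
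\end{proof}

\end{document}
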